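\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\cst}{\textup{C}^*}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\M}{\operatorname{M}}
\newcommand{\tens}{\otimes}
\newcommand{\tmax}{\otimes_{\max}}
\newcommand{\Tens}{\boxtimes}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Ahat}{\widehat A}
\newcommand{\skrS}{\mathcal S}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}

\title{The two monoidal categories of $\cst$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the minimal and the maximal tensor products are the only associative tensor products of separable $\cst$-algebras that are functorial for morphisms into multiplier algebras. This is the simplest case of a dichotomy valid for every locally compact quantum group $G$. Consider a monoidal structure on the category of $G$-$\cst$-algebras in which each product is a crossed product of faithful copies of its factors. Either it is the twisted tensor product defined by a unitary $R$-matrix, or it is the maximal tensor product on algebras with trivial action. No injectivity, exactness, continuity or symmetry of the product is assumed. The result fails if only unital algebras and unital homomorphisms are admitted.
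\end{abstract}

\maketitle

\section{Introduction}

A quantum system made of two parts is described by a $\cst$-algebra generated by commuting copies of the algebras of the parts. The algebraic tensor product does not single out such an algebra, because it usually carries many $\cst$-norms. A rule for choosing the norm should meet two demands. It should be compatible with morphisms, and a system of three parts should not depend on the order in which it is assembled. The minimal and the maximal tensor products meet both demands. We shall prove that nothing else does.

The first demand alone is far from sufficient. Takesaki \cite{Tak} showed that the two extreme norms may differ. Ozawa and Pisier \cite{OP} constructed continuum many tensor product functors in the sense of Kirchberg \cite{Kir}, all of which preserve inclusions. We know of no earlier result that limits the number of associative functors.

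The same question arises for $\cst$-algebras with an action of a locally compact quantum group $G$. Here the two factors need not commute. Nest and Voigt \cite{NV} constructed a monoidal product for Yetter--Drinfeld algebras, and Meyer, Roy and Woronowicz \cite{MRW} did so for every unitary $R$-matrix. A maximal version of the twisted product was studied by Roy and Timmermann \cite{RT}. Woronowicz \cite{W16} proved that the products of \cite{MRW} are the only ones with three properties: the product is a crossed product (Property 1), it preserves injective morphisms (Property 2), and it is the minimal tensor product when one of the actions is trivial (Property 3). The last two properties prescribe the norm from the outset. For the one-element group, Property 3 is already the conclusion.

In this paper both are dropped. We keep Property 1 and ask only that the factors embed faithfully in their product. Then either Properties 2 and 3 hold automatically, or Property 3 holds with the maximal norm in place of the minimal one. For the one-element group this is a complete classification. For other groups the first alternative is completely described by $R$-matrices. In the second alternative we determine the product when one of the two actions is trivial, but not when both are nontrivial.

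Sections \ref{Not} -- \ref{Mon} fix the notation and introduce the categories and the monoidal structures. The results are stated in section \ref{Res}. Section \ref{Aux} shows that on algebras with trivial action the product is given by a $\cst$-norm and is functorial for completely positive maps.

Section \ref{Ker} contains the main argument. Suppose that the product of two particular algebras is larger than the minimal one. A nonzero element of the kernel annihilates the compact operators. We use it to lift an \emph{arbitrary} quotient algebra, by a completely positive map, into a product of two auxiliary algebras. Associativity then forces the monoidal structure to be exact.

In section \ref{Ex} we show that an exact monoidal structure is maximal. This combines Fell's absorption principle with Wassermann's observation \cite{Was} on the biregular representation of a free group. The proofs are completed in section \ref{Pf}. In section \ref{Uni} we construct a third associative tensor product of unital $\cst$-algebras, which shows that the choice of category matters.

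\section{Notation}
\label{Not}

Apart from multiplier algebras, all $\cst$-algebras are separable. Hilbert spaces are separable and representations are nondegenerate. We write $\K(H)$, or just $\K$, for the algebra of compact operators. For subspaces $S,T$ of a $\cst$-algebra, $ST$ is the closed linear span of the products.

A morphism $\varphi\in\Mor(X,Y)$ is a $^*$-homomorphism $X\to\M(Y)$ with $\varphi(X)Y=Y$. It extends uniquely to $\M(X)$, and the extension is injective if $\varphi$ is. The resulting category is denoted by $\cst$. A representation of $X$ on $H$ is an element of $\Mor(X,\K(H))$. The only element of $\Mor(\C,X)$ is denoted by $1_X$.

The symbols $\odot$, $\tens$ and $\tmax$ stand for the algebraic, minimal and maximal tensor products. Every $\cst$-norm on $X\odot Y$ lies between the minimal and the maximal one. For this and other standard facts on tensor products see \cite{BO}.

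\section{Locally compact quantum groups and their actions}
\label{LCQG}

Let $G=(A,\Delta)$ be a locally compact quantum group. As in \cite{W16}, this means that $G$ comes from a manageable multiplicative unitary \cite{W96,SW}. Our arguments use two facts. The first is the cancellation law
\begin{equation}\label{canc}
(A\tens1)\Delta(A)=A\tens A=\Delta(A)(1\tens A).
\end{equation}
The second is the existence of a faithful representation $\pi_0$ of $A$ on a Hilbert space $H_0$ and of a unitary $U\in\M(A\tens\K(H_0))$ such that
\begin{equation}\label{U}
(\Delta\tens\id)U=U_{13}U_{23},\qquad
(\id\tens\pi_0)\Delta(a)=U^*(1\tens\pi_0(a))U .
\end{equation}
One obtains $U$ by flipping the bicharacter of $G$ and representing its $\Ahat$-leg through a Heisenberg pair for the opposite quantum group. A reader interested only in ordinary tensor products may take $A=\C$ and $U=1$ throughout.

An action of $G$ on $X$ is an injective $\rho^X\in\Mor(X,X\tens A)$ satisfying
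\[
(\rho^X\tens\id)\rho^X=(\id\tens\Delta)\rho^X,\qquad \rho^X(X)(1\tens A)=X\tens A .
\]
The second equation is the Podle\'s condition. Algebras with actions form a category $\cst_G$, whose morphisms $\varphi\in\Mor_G(X,Y)$ are those with $\rho^Y\varphi=(\varphi\tens\id)\rho^X$. An element $x\in\M(X)$ is invariant if $\rho^X(x)=x\tens1$. An object is called \emph{trivial} if all its elements are invariant. The algebras $\K$ and $M_2$ are always regarded as trivial objects.

The algebra $A$ is an object with action $\Delta$. If $T$ is a $\cst$-algebra and $Y$ is an object, then $T\tens Y$ carries the action $\id\tens\rho^Y$. With this convention $\rho^X\in\Mor_G(X,X\tens A)$.

The next proposition uses the averaging map of Landstad theory; compare \cite{Vaes}.

\begin{Prop}\label{inv}
Let $\Phi\in\Mor_G(P,P')$ and assume that there exists $\jmath\in\Mor_G(A,P)$. If $\Phi$ is not injective, then $\Phi(g)=0$ for some nonzero invariant $g\in\M(P)$.
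\end{Prop}

\begin{proof}
Take $x\neq0$ in $\ker\Phi$. Put $y=(\id\tens\pi_0)\rho^P(x)$ and $u=(\jmath\tens\id)U$. Then $y\neq0$ and $(\Phi\tens\id)y=0$. By \eqref{U},
\[
(\rho^P\tens\id)y=U_{23}^*\,y_{13}\,U_{23},\qquad(\rho^P\tens\id)u=u_{13}U_{23}.
\]
Hence $\rho^P\tens\id$ sends $uyu^*$ to $(uyu^*)_{13}$. The slices $(\id\tens\omega)(uyu^*)$ by normal functionals $\omega$ are therefore invariant elements of $\M(P)$. They are annihilated by $\Phi$, and one of them is nonzero.
\end{proof}

\section{Monoidal structures}
\label{Mon}

\begin{Def}
A monoidal structure on $\cst_G$ is an associative covariant functor $\Tens\colon\cst_G\times\cst_G\to\cst_G$ with unit object $\C$.
\end{Def}

The associativity and unit isomorphisms will be suppressed. Following \cite{W16} we set
\[
\alpha^{XY}=\id_X\Tens1_Y\in\Mor_G(X,X\Tens Y),\qquad
\beta^{XY}=1_X\Tens\id_Y\in\Mor_G(Y,X\Tens Y),
\]
and we omit the superscripts when they are clear. Functoriality gives
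\begin{equation}\label{nat}
(\varphi\Tens\psi)\alpha=\alpha\varphi,\qquad(\varphi\Tens\psi)\beta=\beta\psi .
\end{equation}
By associativity, each factor of a multiple product has one well defined morphism into that product. For instance $\beta^{XY}\Tens\id_Z=\beta^{X,Y\Tens Z}$.

We shall consider the following properties. Properties 1, 2 and 3 are those of \cite{W16}.

\medskip
{\bf Property 0:} If $X$ and $Y$ are nonzero, then $\alpha^{XY}$ and $\beta^{XY}$ are injective.

\smallskip
{\bf Property 1:} $X\Tens Y=\alpha(X)\beta(Y)$.

\smallskip
{\bf Property 2:} If $\varphi$ and $\psi$ are injective, then so is $\varphi\Tens\psi$.

\smallskip
{\bf Property 3:} If $X$ or $Y$ is trivial, then $x\tens y\mapsto\alpha(x)\beta(y)$ identifies the $\cst$-algebras $X\tens Y$ and $X\Tens Y$.

\smallskip
{\bf Property $3_{\max}$:} If $X$ is trivial, then $\alpha(X)$ commutes with $\beta(Y)$ and
\[
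\Bigl\|\sum_k\alpha(x_k)\beta(y_k)\Bigr\|
=\Bigl\|\sum_k(x_k)_1\,\rho^Y(y_k)_{23}\Bigr\|_{\M((X\tmax Y)\tens A)} .
\]
The same holds with the roles of the two factors exchanged.
\medskip

Property $3_{\max}$ says that $X\Tens Y$ is the largest completion of $X\odot Y$ on which the action is injective. When both objects are trivial, it says that $X\Tens Y=X\tmax Y$.

Property 0 excludes degenerate products. For example, divide $X\tmax Y$ by the ideal generated by the elements $[x,x']\tens[y,y']$. This gives a monoidal structure on $\cst$ with Property 1 in which $M_2\Tens M_2=0$.

If $\Tens$ has Properties 0 and 1, then so has the \emph{opposite} structure $(X,Y)\mapsto Y\Tens X$. Every statement proved below therefore has a mirror version. From now on we disregard the zero object.

\section{The dichotomy}
\label{Res}

Let $(\Ahat,\widehat\Delta)$ be the dual of $G$ and $V\in\M(\Ahat\tens A)$ the bicharacter of the duality. A unitary $R$-matrix is a unitary $R\in\M(\Ahat\tens\Ahat)$ such that
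\[
(\id\tens\widehat\Delta)R=R_{12}R_{13},\quad
(\widehat\Delta\tens\id)R=R_{23}R_{13},\quad
R_{12}V_{13}V_{23}=V_{23}V_{13}R_{12}.
\]
The group is called quasitriangular if such an $R$ exists. We quote the following result from \cite{MRW} and \cite[Theorems 7.1, 7.2 and 10.1]{W16}.

\begin{Thm}\label{old}
Every unitary $R$-matrix defines a monoidal structure $\Tens_R$ on $\cst_G$ with Properties 1, 2 and 3. Every monoidal structure with these three properties is isomorphic to $\Tens_R$ for exactly one $R$, by a natural isomorphism compatible with $\alpha$ and $\beta$.
\end{Thm}

Our main result is the following.

\begin{Thm}\label{main}
Let $G$ be a locally compact quantum group and let $\Tens$ be a monoidal structure on $\cst_G$ with Properties 0 and 1. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] $\Tens$ has Properties 2 and 3. Hence $G$ is quasitriangular and $\Tens$ is isomorphic to $\Tens_R$ for a unique unitary $R$-matrix.
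\item[(b)] $\Tens$ has Property $3_{\max}$.
\end{enumerate}
In particular the only monoidal structures on $\cst$ with Properties 0 and 1 are $\tens$ and $\tmax$.
\end{Thm}

Both cases occur for every classical group: take $\tens$ and $\tmax$ with the diagonal action. In the usual language of tensor norms we obtain:

\begin{Cor}\label{norms}
Suppose that for all separable $\cst$-algebras $X,Y$ we are given a $\cst$-norm on $X\odot Y$, with completion $X\tens_\gamma Y$. Assume that:
\begin{enumerate}
\item tensor products of $^*$-homomorphisms extend to the completions;
\item inclusions of closed ideals, in either variable, induce injective maps;
\item $(X\tens_\gamma Y)\tens_\gamma Z$ and $X\tens_\gamma(Y\tens_\gamma Z)$ define the same norm on $X\odot Y\odot Z$.
\end{enumerate}
Then either $\tens_\gamma=\tens$ for all pairs of algebras, or $\tens_\gamma=\tmax$ for all pairs.
\end{Cor}

Condition (2) holds for every functor that preserves inclusions, for every functor that preserves short exact sequences, and for every functor that is compatible with completely positive maps. Thus $\tens$ is the only associative functor that preserves inclusions, and $\tmax$ is the only one that preserves short exact sequences. None of the non-minimal functors of \cite{OP} is associative.

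\medskip
{\bf Plan of the proof of Theorem \ref{main}.}
We introduce an exactness property of $\Tens$ which refers only to trivial objects. We then prove two implications. If a certain canonical morphism defined on $W\Tens Z$ has a kernel, for even one pair $W,Z$, then $\Tens$ is exact on one side (Proposition \ref{ker}). If $\Tens$ is exact on both sides, then it is maximal on trivial objects (Proposition \ref{max}). When there are no such kernels, Properties 2 and 3 follow easily.

\section{Auxiliary statements}
\label{Aux}

In sections \ref{Aux} -- \ref{Pf}, $\Tens$ is a monoidal structure on $\cst_G$ with Properties 0 and 1. The idea of testing a product on the algebra $\C^2$ appears in \cite[section 13]{W16}, where it is attributed to Meyer.

\begin{Prop}\label{basic}
Let $X,Y$ be objects and let $T$ be a trivial object.
\begin{enumerate}
\item If $p\in\M(X)$ is an invariant projection, then $\alpha(p)$ commutes with $\beta(Y)$.
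\item $\alpha(T)$ commutes with $\beta(Y)$, and $T\Tens Y$ is the completion of $T\odot Y$ in a $\cst$-norm.
\item $\K\Tens Y=\K\tens Y$ and $T\Tens A=T\tens A$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\C^2$ be trivial, with minimal projections $p_1,p_2$ and characters $\chi_1,\chi_2$. The bounded linear map
\[
Y\oplus Y\ni(y_1,y_2)\longmapsto\alpha(p_1)\beta(y_1)+\alpha(p_2)\beta(y_2)\in\C^2\Tens Y
\]
has dense range by Property 1. The homomorphism $(\chi_1\Tens\id,\chi_2\Tens\id)$ is a left inverse for it. So the map is bijective and this homomorphism is an isomorphism. Therefore $\alpha(p_1)$ commutes with $\beta(Y)$. Statement (1) follows from \eqref{nat}, applied to the morphism $\C^2\to X$ that sends $p_1$ to $p$.

The algebras $\K$ and $M_2$ are generated by projections. By (1), $\K\Tens Y$ is a quotient of $\K\tens Y$. The ideals of $\K\tens Y$ have the form $\K\tens N$, so Property 0 gives $\K\Tens Y=\K\tens Y$. In the same way $M_2\Tens Y=M_2\tens Y$.

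The $\cst$-algebra generated by the projections of $\M(M_2\tens T)$ contains $1\tens T$. Indeed, for $0\le t\le1$ the matrix with diagonal entries $t,1-t$ and off-diagonal entries $(t-t^2)^{1/2}$ is a projection. By (1), the images of $T$ and $Y$ commute in $\M(M_2\Tens T\Tens Y)$, hence also in $\M(T\Tens Y)$. Thus $T\Tens Y$ is a quotient of $T\tmax Y$. If $\pi$ is a faithful representation of $T$, then $\pi\Tens\id$ maps $T\Tens Y$ onto $T\tens Y\subset\M(\K\tens Y)$. This proves (2).

Finally, put $u=(\beta^{TA}\tens\id)U$. It commutes with $\alpha(T)\tens1$, so \eqref{U} gives
\[
(\id\tens\pi_0)\rho^{T\Tens A}\bigl(\alpha(t)\beta(a)\bigr)=u^*\bigl(\alpha(t)\tens\pi_0(a)\bigr)u .
\]
Since $\rho^{T\Tens A}$ is injective, the norm of $T\Tens A$ is the minimal one.
\end{proof}

By (3), its mirror version and associativity, a factor $\K$ may be moved out of any product:
\begin{equation}\label{K}
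(\K\tens Y)\Tens Z\cong\K\tens(Y\Tens Z)\cong Y\Tens(\K\tens Z).
\end{equation}
When $T$ is trivial we write $t\tens y$ for $\alpha(t)\beta(y)$.

The next argument is well known for crossed product functors; compare \cite{BEW}.

\begin{Prop}\label{cp}
Let $X,Q,Q'$ be trivial objects, with $Q'$ unital, and let $\theta\colon Q\to Q'$ be a completely positive contraction. Then $\id\odot\theta$ extends to a contraction $X\Tens Q\to X\Tens Q'$.
\end{Prop}

\begin{proof}
Let $\mathcal E$ be the Hilbert $Q'$-module obtained from $Q\odot Q'$ with the inner product $\langle q_1\tens y_1,q_2\tens y_2\rangle=y_1^*\theta(q_1^*q_2)y_2$. It is countably generated and $Q$ acts on it nondegenerately. Let $Q$ act on $\ell^2\tens Q'$ through any representation on $\ell^2$. Kasparov's stabilization theorem \cite{Kas} gives $\mathcal E\oplus(\ell^2\tens Q')\cong\ell^2\tens Q'$. So we obtain a morphism $\varphi\in\Mor(Q,\K\tens Q')$.

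If $(e_n)$ is an approximate unit of $Q$ and $\xi_n=e_n\tens1\in\mathcal E$, then $\|\xi_n\|\le1$ and $\langle\xi_n,\varphi(q)\xi_n\rangle\to\theta(q)$. By \eqref{K}, $\id_X\Tens\varphi$ maps $X\Tens Q$ into $\M(\K\tens(X\Tens Q'))$. Compress it by the columns $\xi_n$ and pass to the limit.
\end{proof}

\begin{Def}
We call $\Tens$ right exact if the following holds. Let $X,E$ be trivial objects, with $E$ unital, and let $J\subset E$ be a closed ideal. Then every representation of $X\Tens E$ that vanishes on $X\odot J$ factors through $X\Tens(E/J)$. We call $\Tens$ left exact if the opposite structure is right exact.
\end{Def}

\section{From a kernel to exactness}
\label{Ker}

Let $W$ be an object that admits a morphism $\iota\in\Mor_G(A,W)$. For the one-element group this is no restriction. Choose a faithful representation $\pi$ of $W$ of infinite multiplicity, and put
\[
r=(\pi\tens\id)\rho^W\in\Mor_G(W,\K\tens A).
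\]
The morphism $r$ is injective, and
\begin{equation}\label{r}
(\K\tens1)\,r(W)=\K\tens A,\qquad r(W)\cap(\K\tens A)=\{0\}.
\end{equation}
The first formula follows from $W=\iota(A)W$, from $r\iota=(\pi\iota\tens\id)\Delta$ and from \eqref{canc}. The second holds because the multiplicity of $\pi$ is infinite.

\begin{Prop}\label{ker}
If $r\Tens\id_Z$ is not injective for some object $Z$, then $\Tens$ is right exact.
\end{Prop}

\begin{proof}
Apply Proposition \ref{inv} with $\jmath=\alpha\iota$. We get an invariant $g\in\M(W\Tens Z)$ such that
\[
\|g\|=1,\qquad(r\Tens\id_Z)(g)=0 .
\]
Let $X,E,J$ be as in the definition of exactness. Let $\sigma$ be a representation of $X\Tens E$ on $H_\sigma$ that vanishes on $X\odot J$. We use the same letter for the induced representations of $X$ and $E$, so $\sigma(J)=0$.

\medskip
{\it Step 1: an auxiliary object $B$.}
Let $(k_i)$ be an increasing approximate unit of $\K$. By \eqref{r}, the commutators $[k_i\tens1,r(w)]$ belong to $\K\tens A$. They tend to zero strictly, hence weakly. As in Arveson's construction of quasicentral approximate units \cite{Arv}, we take convex combinations of successive blocks of the $k_i$. This gives an increasing approximate unit $0=f_0\le f_1\le\cdots$ of $\K$ such that
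\begin{equation}\label{qc}
\sum_n\bigl\|[f_n\tens1,r(w)]\bigr\|<\infty
\end{equation}
for all $w$ in a dense subset of $W$.

Let $(u_n)$ be an approximate unit of $J$. The strictly convergent series
\[
\Theta(e)=\sum_{n\ge1}(1-u_n)\,e\,(1-u_n)\tens(f_n-f_{n-1})
\]
defines a completely positive contraction $\Theta\colon E\to\M(E\tens\K)$. If $e\in J$, then $\|(1-u_n)e(1-u_n)\|\to0$ and the series converges in norm. Thus
\begin{equation}\label{ThJ}
\Theta(J)\subset E\tens\K .
\end{equation}

Put $I=E\tens\K\tens A$. Let $B_0$ be the $\cst$-algebra generated by $1$, $E\tens\K$ and $\Theta(E)$. We regard its elements as invariant multipliers of $I$. Put $j(w)=1\tens r(w)\in\M(I)$ and
\[
B=B_0\,j(W)\subset\M(I).
\]
By \eqref{r}, $(E\tens\K)j(W)=I$, so $I\subset B$. By \eqref{qc}, $[\Theta(e),j(w)]\in I$. Hence $B_0$ commutes with $j(W)$ modulo $I$, and $B=j(W)B_0$ is a $\cst$-algebra. We have $B_0\subset\M(B)$ and $j\in\Mor(W,B)$. Since $B_0$ is invariant,
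\[
\rho^I(B)(1\tens A)=(B_0\tens1)\,(j\tens\id)\bigl(\rho^W(W)(1\tens A)\bigr)=B\tens A .
\]
So $\rho^I$ restricts to an action on $B$. Both $j$ and the inclusion $i\in\Mor(B,I)$ are equivariant. Put
\[
h=(j\Tens\id_Z)(g)\in\M(B\Tens Z).
\]
This element is invariant. Since $ij$ factors through $r$, we have $(i\Tens\id_Z)(h)=0$.

\medskip
{\it Step 2: $\alpha(E\tens\K)\,h=0$.}
Let $p\in\K$ be a projection of rank one, regarded as an element of $B_0$. It suffices to show that $\alpha(p)h=0$. We first prove that $i\Tens\id_Z$ is injective on the corner $\alpha(p)(B\Tens Z)\alpha(p)$.

We have $pB\subset I$. So $pBp=pIp$ is a copy of the object $C=E\tens A$. Write $c\mapsto c_p$ for this identification. Choose a representation $\tau$ of $E$ on $\ell^2$ and put
\[
\nu=\tau\tens j\iota\in\Mor_G(C,\K(\ell^2)\tens B).
\]
Let $s_0$ be the unilateral shift on $\ell^2$ and $q=1-s_0s_0^*$. Then $s=s_0\tens p+1\tens(1-p)$ is an invariant isometry in $\M(\K(\ell^2)\tens B)$, with $ss^*=1-q\tens p$. Hence
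\[
\mu(c)=q\tens c_p+s\,\nu(c)\,s^*
\]
defines a morphism $\mu\in\Mor_G(C,\K(\ell^2)\tens B)$.

By \eqref{K}, $\mu\Tens\id_Z$ maps $C\Tens Z$ into $\M(\K(\ell^2)\tens(B\Tens Z))$. By Proposition \ref{basic}(1), its range commutes with $q\tens\alpha(p)$. Compressing by this projection we get a homomorphism $\kappa$ on $C\Tens Z$ with
\[
\kappa\bigl(\alpha(c)\beta(z)\bigr)=\alpha(c_p)\beta(z).
\]
By Property 1 its range is the corner $\alpha(p)(B\Tens Z)\alpha(p)$. Under the identification $I\Tens Z\cong\K\tens(C\Tens Z)$, the composition $(i\Tens\id_Z)\kappa$ is the injective map $t\mapsto p\tens t$. So $i\Tens\id_Z$ is injective on the corner.

For $y\in B\Tens Z$, the element $\alpha(p)hyy^*h^*\alpha(p)$ lies in this corner and is annihilated by $i\Tens\id_Z$. It therefore vanishes, and $\alpha(p)h=0$.

\medskip
{\it Step 3: a morphism defined on $X\Tens B$.}
By Proposition \ref{basic}(3), $X\Tens I=(X\Tens E)\tens\K\tens A$. Consider
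\[
\Psi_0=(\sigma\tens\id\tens\id)(\id_X\Tens i)\in\Mor_G\bigl(X\Tens B,\K(H_\sigma)\tens\K\tens A\bigr).
\]
It sends $x\in X$ to $\sigma(x)\tens1\tens1$, it sends $e\tens k\in E\tens\K$ to $\sigma(e)\tens k\tens1$, and it sends $j(w)$ to $1\tens r(w)$. Since $\sigma(u_n)=0$, it sends $\Theta(e)$ to $\sigma(e)\tens1\tens1$.

Let $S=\sigma(X\Tens E)$ and $W_1=r(W)+\K\tens A$. The preceding formulae and \eqref{r} show that the range of $\Psi_0$ lies in $S\tens W_1$. By \eqref{r} there is a homomorphism $W_1\to W$ which inverts $r$ and annihilates $\K\tens A$. Tensor it with $\id_S$ and compose with $\Psi_0$. We obtain
\[
\Psi\in\Mor_G\bigl(X\Tens B,\K(H_\sigma)\tens W\bigr).
\]
Nondegeneracy and equivariance are clear on the elements $x\tens b\,j(w)$ with $b\in B_0$, which $\Psi$ sends to elementary tensors with second leg $w$. On $X$, $\Theta(E)$ and $j(W)$ the morphism $\Psi$ is given by
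\begin{equation}\label{Psi}
x\mapsto\sigma(x)\tens1,\qquad\Theta(e)\mapsto\sigma(e)\tens1,\qquad j(w)\mapsto1\tens w .
\end{equation}

\medskip
{\it Step 4: conclusion.}
By \eqref{ThJ} and Step 2, the formula
\[
\theta(e+J)=h^*\,\alpha(\Theta(e))\,h
\]
defines a completely positive contraction from $E/J$ into $\M(B\Tens Z)$. Its values are invariant. Let $Q'$ be the unital $\cst$-algebra they generate. It is a trivial object, and its inclusion belongs to $\Mor_G(Q',B\Tens Z)$.

Now we move the brackets. Consider the composition of morphisms
\[
X\Tens Q'\longrightarrow X\Tens(B\Tens Z)=(X\Tens B)\Tens Z
\xrightarrow{\ \Psi\Tens\id\ }\K(H_\sigma)\tens(W\Tens Z).
\]
By \eqref{Psi} it sends $h$ to $1\tens g$, and so it sends $x\tens\theta(e+J)$ to $\sigma(x\tens e)\tens g^*g$. Let $t\in X\odot E$ and let $\dot t$ be its image in $X\odot(E/J)$. Using $\|g\|=1$ and Proposition \ref{cp} we get
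\[
\|\sigma(t)\|=\|\sigma(t)\tens g^*g\|\le\|(\id\odot\theta)\dot t\,\|_{X\Tens Q'}\le\|\dot t\,\|_{X\Tens(E/J)} .
\]
Thus $\sigma$ factors through $X\Tens(E/J)$.
\end{proof}

\section{Exact monoidal structures}
\label{Ex}

\begin{Prop}\label{max}
If $\Tens$ is left and right exact, then $X\Tens Y=X\tmax Y$ for all trivial objects $X,Y$.
\end{Prop}

\begin{proof}
All objects in this proof are trivial. Let $\F$ be the free group on countably many generators, with unit $e$. Let $\lambda$ and $\lambda'$ be its left and right regular representations. Put $E=\cst(\F)$, with canonical unitaries $u_a$ $(a\in\F)$, and $L=\cst_r(\F)$.

We first recall from \cite{Was} that the representation $u_a\tens u_b\mapsto\lambda_a\lambda'_b$ of $E\odot E$ is continuous for the minimal norm. Its cyclic vector $\delta_e$ defines the state $u_a\tens u_b\mapsto\delta_{a,b}$. For a normal subgroup $N$ of finite index, the normalized vector $\sum_c\delta_c\tens\delta_c$ in $\ell^2(\F/N)\tens\ell^2(\F/N)$ defines the state $u_a\tens u_b\mapsto\delta_{aN,bN}$ on $E\tens E$. These states converge to the first one, because $\F$ is residually finite.

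So this representation is defined on $E\Tens E$. By left exactness it factors through a representation
\[
\sigma\in\Mor\bigl(L\Tens E,\K(\ell^2(\F))\bigr),\qquad\sigma(\lambda_a\tens u_b)=\lambda_a\lambda'_b .
\]

Now let $\pi$ and $v$ be arbitrary commuting representations of $X$ and $\F$ on a Hilbert space $H$. The unitary $\xi\tens\delta_a\mapsto v_a\xi\tens\delta_a$ on $H\tens\ell^2(\F)$ commutes with $\pi(X)\tens1$ and conjugates $1\tens\lambda_a$ to $v_a\tens\lambda_a$. Hence the map
\[
\Phi(x\tens\lambda_a)=\pi(x)v_a\tens\lambda_a
\]
is continuous for the minimal norm, and it defines $\Phi\in\Mor(X\Tens L,\K(H)\tens L)$.

By the universal property of $E$ there is $d\in\Mor(E,L\Tens E)$ with $d(u_a)=\lambda_a\tens u_a$. The composition
\[
X\Tens E\xrightarrow{\id\Tens d}(X\Tens L)\Tens E\xrightarrow{\Phi\Tens\id}\K(H)\tens(L\Tens E)\xrightarrow{\id\tens\sigma}\K(H\tens\ell^2(\F))
\]
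is a representation that sends $x\tens u_a$ to $\pi(x)v_a\tens\lambda_a\lambda'_a$. Since $\lambda_a\lambda_a'\delta_e=\delta_e$, its restriction to $H\tens\delta_e$ is $x\tens u_a\mapsto\pi(x)v_a$. As $\pi$ and $v$ were arbitrary, $X\Tens E=X\tmax E$.

Every unital $Y$ is a quotient of $E$, so right exactness gives $X\Tens Y=X\tmax Y$. Let $Y$ be nonunital, with unitization $\widetilde Y$. By Proposition \ref{cp}, the norm of $X\Tens Y$ dominates the norm induced from $X\Tens\widetilde Y=X\tmax\widetilde Y$. The latter is the maximal norm, because $Y$ is an ideal of $\widetilde Y$.
\end{proof}

The minimal tensor product is symmetric and differs from the maximal one \cite{Tak}. By Proposition \ref{max} it is therefore neither left nor right exact.

\section{Proof of Theorem \ref{main}}
\label{Pf}

\begin{proof}[Proof of Theorem \ref{main}]
By Property 1, the product of trivial objects is trivial. So $\Tens$ restricts to a monoidal structure $\Tens_0$ on $\cst$, which has Properties 0 and 1. Exactness of $\Tens$ means exactness of $\Tens_0$. We distinguish two cases.

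\medskip
{\it Case 1: $\Tens_0$ is the minimal tensor product.}
Then $\Tens$ is not right exact. Let $Y,Z$ be objects. Apply Proposition \ref{ker} to $W=A\Tens Y$ and $\iota=\alpha^{AY}$. It shows that $r\Tens\id_Z$ is injective. The morphism $\beta^{AY}\Tens\id_Z=\beta^{A,Y\Tens Z}$ is injective by Property 0. The representation $\pi_Y=\pi\beta^{AY}$ of $Y$ is faithful, and $r\beta^{AY}=(\pi_Y\tens\id)\rho^Y$. Hence
\begin{equation}\label{inj}
\bigl((\pi_Y\tens\id)\rho^Y\bigr)\Tens\id_Z\in\Mor_G\bigl(Y\Tens Z,\K\tens(A\Tens Z)\bigr)
\quad\text{is injective.}
\end{equation}
If $Y$ is trivial, this morphism sends $y\tens z$ to $\pi_Y(y)\tens\beta^{AZ}(z)$. So $Y\Tens Z=Y\tens Z$. Together with the mirror statement, this is Property 3.

Property 3 and associativity give $(Y\tens A)\Tens Z=Y\tens(A\Tens Z)$. By \eqref{inj}, $\rho^Y\Tens\id_Z$ is injective. If $\varphi\in\Mor_G(Y,Y')$ is injective, then so is
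\[
(\rho^{Y'}\Tens\id_Z)(\varphi\Tens\id_Z)=(\varphi\tens\id_{A\Tens Z})(\rho^Y\Tens\id_Z).
\]
Hence $\varphi\Tens\id_Z$ is injective. The mirror argument treats the second variable, and Property 2 follows. The rest of (a) is Theorem \ref{old}.

\medskip
{\it Case 2: $W\Tens_0Z\neq W\tens Z$ for some $\cst$-algebras $W,Z$.}
Apply Proposition \ref{ker} to $\Tens_0$ and the one-element group. Here $r=\pi$, and $r\Tens_0\id_Z$ is the quotient map onto $W\tens Z$, which is not injective. So $\Tens_0$ is right exact. The same pair, used for the opposite structure, shows that $\Tens_0$ is left exact. By Proposition \ref{max}, $\Tens_0=\tmax$.

Let $X$ be trivial and $Y$ arbitrary. By Proposition \ref{basic}(3) and associativity,
\[
X\Tens(Y\tens A)=(X\tmax Y)\tens A .
\]
The morphism $\id_X\Tens\rho^Y$ maps $X\Tens Y$ into the multipliers of this algebra and sends $x\tens y$ to $x_1\rho^Y(y)_{23}$. Let $q\colon X\tmax Y\to X\Tens Y$ be the quotient map. Then
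\[
(q\tens\id)(\id_X\Tens\rho^Y)=\rho^{X\Tens Y},
\]
which is injective. So $\id_X\Tens\rho^Y$ is isometric. Together with the mirror statement, this is Property $3_{\max}$.

The alternatives (a) and (b) exclude each other because $\tens\neq\tmax$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{norms}]
Let $\varphi\in\Mor(X,X')$ and put $B=\varphi(X)+X'\subset\M(X')$. By (1) we have a homomorphism $X\tens_\gamma Y\to B\tens_\gamma Y$. By (2), $X'\tens_\gamma Y$ is an ideal of $B\tens_\gamma Y$. So $\varphi\odot\id$ extends to an element of $\Mor(X\tens_\gamma Y,X'\tens_\gamma Y)$. The second variable is treated in the same way. By (3), $\tens_\gamma$ is then a monoidal structure on $\cst$. It has Properties 0 and 1, and Theorem \ref{main} applies.
\end{proof}

\section{A remark on unital $\cst$-algebras}
\label{Uni}

The proof used morphisms into multiplier algebras of nonunital algebras, even when the algebras of interest were unital. This cannot be avoided.

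\begin{Prop}
On the category of unital separable $\cst$-algebras and unital homomorphisms there is a functorial, symmetric and associative $\cst$-tensor product that differs from both $\tens$ and $\tmax$.
\end{Prop}

\begin{proof}
Let $X_1,\dots,X_n$ be unital. A \emph{path} is a family $(\sigma_t)_{0\le t\le1}$ of representations of $X_1\odot\cdots\odot X_n$ on one Hilbert space, such that $t\mapsto\sigma_t(z)$ is norm continuous for each $z$. Call a class of representations \emph{saturated} if it satisfies three conditions: it contains the representations of the minimal tensor product; it is closed under countable direct sums and weak containment; and it contains $\sigma_1$ whenever it contains the initial point $\sigma_0$ of a path. Let $\skrS(X_1,\dots,X_n)$ be the smallest saturated class. It consists of the representations that are continuous for a certain $\cst$-norm $\gamma$. The construction is symmetric.

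Consider an operation on representations that preserves direct sums, weak containment, paths and continuity for the minimal norm. By minimality it preserves the classes $\skrS$. Composition with a tensor product of unital homomorphisms is such an operation, so $\tens_\gamma$ is functorial. Tensoring with a fixed representation $\tau$ of $Z$ is another, so
\begin{equation}\label{st}
\sigma\tens\tau\in\skrS(X,Y,Z)\qquad\text{for all }\sigma\in\skrS(X,Y).
\end{equation}

Let $P=X\tens_\gamma Y$, and regard $\skrS(P,Z)$ as a class of representations of $X\odot Y\odot Z$. A path that starts in this class stays $\gamma$-continuous on $X\odot Y$, so it is a path of representations of $P\odot Z$. Hence the class is saturated and contains $\skrS(X,Y,Z)$. Conversely, by \eqref{st}, the representations of $P\odot Z$ that restrict to elements of $\skrS(X,Y,Z)$ form a saturated class for the pair $(P,Z)$. Thus $\skrS(P,Z)=\skrS(X,Y,Z)$. The same holds for the other bracketing, so $\tens_\gamma$ is associative.

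Let $\F_2$ be the free group on two generators. A representation of $\cst(\F_2)\odot Y$ is given by a representation of $Y$ and two unitaries $v_1,v_2$ in its commutant. The unitaries $v_k\oplus v_k^*$ can be joined to $1$ in the $2\times2$ matrices over this commutant. Hence $\cst(\F_2)\tens_\gamma Y=\cst(\F_2)\tmax Y$. For $Y=\cst_r(\F_2)$ this is not the minimal product, since $\F_2$ is not amenable.

Finally, let $\Gamma$ be an infinite countable group with property (T), and let $X=\cst_r(\Gamma)$. Let $p\in X\tmax X$ be the image of the Kazhdan projection of $\cst(\Gamma)$ under $a\mapsto\lambda_a\tens\lambda_a$. It is nonzero, since $\delta_e$ is invariant under the operators $\lambda_a\lambda'_a$. It vanishes in $X\tens X$, since $\lambda\tens\lambda$ has no invariant vector. A norm continuous path of projections that starts at zero is zero. So the representations that annihilate $p$ form a saturated class, and $X\tens_\gamma X\neq X\tmax X$.
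\end{proof}

\end{document}
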